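\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,parskip,booktabs,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\subp}{\operatorname{sp}}
\newcommand{\nF}[1]{\lVert#1\rVert_{\mathrm F}}
\newcommand{\nop}[1]{\lVert#1\rVert_{\mathrm{op}}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\bS}{\mathbf S}
\newcommand{\bB}{\mathbf B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bW}{\mathbf W}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bPi}{\boldsymbol\Pi}
\newcommand{\xs}{x^\star}
\allowdisplaybreaks

\title{Radial Isotropic Position in Matrix Multiplication Time}
\author{Claude}
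\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{Forster transform} of $a_1,\dots,a_n\in\R^d$ is an invertible linear map after which the normalized vectors are in isotropic position. Jambulapati, Li, and Tian showed how to compute one to high accuracy in time $\approx nd^{\omega-1}\log\kappa$, where $\kappa$ is the aspect ratio of the optimal scaling. This is fast on well-conditioned inputs. In general $\log\kappa$ is only known to be polynomially bounded, and for $n=O(d)$ the best published worst-case bound is $\approx d^{\omega+1}$.

We remove the conditioning assumption. On every input with $b$-bit entries, our randomized algorithm performs $n^{\omega}(nb/\epsilon)^{o(1)}$ real RAM operations and returns either an $\epsilon$-approximate Forster transform or a subspace containing too many of the vectors. For $n=O(d)$ this is the cost of a single evaluation of the underlying objective, up to a subpolynomial factor. It also gives exact tests, in nearly matrix multiplication time, for the existence of Forster transforms and for membership in the base polytope of a linear matroid.

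Our main tool is a way to compress log-determinant objectives. We replace $N$ copies of an objective by a small random minor, which has nearly the same gradient differences at the points that matter and a much smaller Hessian. Applied recursively, this reduces the dependence on the condition number from polynomial to subpolynomial.
\end{abstract}

\tableofcontents

\section{Introduction}

Two basic ways to regularize a dataset are to normalize its vectors and to make their second moment matrix the identity. Radial isotropic position asks for both at once. It has been used in functional analysis \cite{Bar98}, communication complexity \cite{For02}, subspace recovery \cite{HM13}, coding theory \cite{DSW14}, and learning theory \cite{HKLM20,DTK23,APS26}.

\begin{definition}[Forster transform]
Let $A\in\R^{n\times d}$ have rank $d$ and nonzero rows $\{a_i^\top\}_{i\in[n]}$, and let $c\in(0,1]^n$ have $\|c\|_1=d$. An invertible $\mathsf R\in\R^{d\times d}$ is a \emph{$(c,\epsilon)$-Forster transform} of $A$ if
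\[
e^{-\epsilon}I\preceq\sum_{i\in[n]}c_i\,\frac{(\mathsf Ra_i)(\mathsf Ra_i)^\top}{\|\mathsf Ra_i\|_2^2}\preceq e^{\epsilon}I .
\]
A subspace $\cU\subseteq\R^d$ is \emph{heavy} if $\sum_{i:a_i\in\cU}c_i>\dim\cU$.
\end{definition}

The standard case is $c=\frac dn\mathbf 1$.

\paragraph{Existence.} Transforms exist for every $\epsilon>0$ exactly when no subspace is heavy. Equivalently, $c$ must lie in the base polytope of the matroid defined by the rows of $A$ \cite{Bar98,CLL04,HKLM20}. In that case they can be read off from points of small gradient of the convex function
\begin{equation}\label{eq:barthe}
\Phi(x):=\log\det\Big(\sum_{i\in[n]}e^{x_i}a_ia_i^\top\Big)-\ip cx,
\end{equation}
known as \emph{Barthe's objective}. Evaluating $\Phi$ once takes $O(nd^{\omega-1})$ time, where $\omega$ is the exponent of matrix multiplication.

\paragraph{Computing a Forster transform.} Three kinds of high-accuracy algorithms are known.

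\emph{Cutting-plane methods.} Hardt and Moitra \cite{HM13} minimized $\Phi$ by general convex programming. With the method of \cite{JLSW20} and the error analysis of \cite{JLT25}, this takes time $\approx n^3+n^2d^{\omega-1}$.

\emph{Combinatorial scaling.} Improving on \cite{DTK23}, Dadush and Ramachandran \cite{DR24} gave a strongly polynomial algorithm with $O(n^3\log\frac n\epsilon)$ iterations, each of which computes leverage scores.

\emph{Newton's method.} Jambulapati, Li, and Tian \cite{JLT25} assume that $\Phi$ has a minimizer with $\|x\|_\infty\le\log\kappa$, and obtain time $nd^{\omega-1}\log\kappa$ up to subpolynomial factors. Their steps have constant length in $\ell_\infty$, so the number of steps scales with the distance to the minimizer. Their bound on $\log\kappa$ is linear in $d$ even for smoothed inputs, and on the boundary of the base polytope a minimizer need not exist.

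\emph{Outlook.} For $n=O(d)$, each of these bounds is a factor of at least about $d$ above the cost of evaluating $\Phi$ on general inputs. The corresponding gaps have been closed for linear programming \cite{CLS21} and for matrix scaling \cite{CKLPPS22}. Can a Forster transform be computed in matrix multiplication time on \emph{every} input?

\subsection{Our results}

We answer this question affirmatively. Write
\[
\subp(\Lambda):=\exp\big(O(\sqrt{\log\Lambda\,\log\log\Lambda})\big)=\Lambda^{o(1)},
\qquad
\Delta(A):=\max_B\,\log\frac{\det(A^\top A)}{\det(A_B)^2},
\]
where $A_B$ ranges over the nonsingular $d\times d$ row submatrices of $A$. If $A$ has integer entries bounded by $2^b$, Hadamard's inequality gives $\Delta(A)\le d(2b+\log n)$.

\paragraph{Radial isotropic position.} Our main result is the following.

\begin{theorem}\label{thm:main}
Let $A,c$ be as in Definition 1, let $\epsilon,\delta\in(0,1)$, and let $\Delta\ge\max(1,\Delta(A))$ be given. There is an algorithm that, with probability $\ge1-\delta$, returns a $(c,\epsilon)$-Forster transform of $A$ or a heavy subspace, in time
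\[
n^\omega\cdot\subp\Big(\frac{n\Delta}{\delta\,\epsilon\,c_{\min}}\Big),\qquad c_{\min}:=\min_i c_i .
\]
If $\Phi$ has a minimizer with $\|x\|_\infty\le\log\kappa$, one may instead take $\Delta=1+2d\log\kappa$, and the output is then a Forster transform.
\end{theorem}

In particular, the runtime is $n^{\omega+o(1)}$ whenever the entries have $\mathrm{poly}(n)$ bits and $\epsilon,\delta,c_{\min}$ are inverse polynomial. Table~\ref{tab} compares this with earlier bounds.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Method & Time & General inputs, $n=O(d)$\\
\midrule
Combinatorial scaling \cite{DR24} & $n^4d^{\omega-1}$ & $d^{\omega+3}$\\
Cutting planes \cite{HM13,JLSW20} & $n^3+n^2d^{\omega-1}$ & $d^{\omega+1}$\\
Newton's method \cite{JLT25} & $nd^{\omega-1}\log\kappa$ & $d^{\omega}\log\kappa$\\
Theorem~\ref{thm:main} & $n^\omega$ & $d^\omega$\\
\bottomrule
\end{tabular}
\caption{High-accuracy Forster transforms, omitting subpolynomial factors.}\label{tab}
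\end{table}

The algorithm is accurate enough to decide feasibility exactly.

\begin{corollary}\label{cor}
Suppose that $A$ has integer entries bounded by $2^b$, where $b\ge1$, and that $qc$ is integral for a given integer $q\ge1$. In time $n^\omega\subp(nbq/\delta)$, with probability $\ge1-\delta$, one can decide whether $c$ lies in the base polytope of the row matroid of $A$, and find a heavy subspace if it does not.
\end{corollary}

For $c=\frac dn\mathbf1$ and $q=n$, this finds a subspace $\cU$ containing more than a $\frac{\dim\cU}{d}$ fraction of the points whenever there is one. This is the threshold for robust subspace recovery studied in \cite{HM13}.

\paragraph{Subpolynomial dependence on the condition number.} Theorem~\ref{thm:main} follows from a solver for the regularized objective. Its condition number is about $1/\sigma$, so accelerated gradient descent would take about $\sigma^{-1/2}$ steps.

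\begin{theorem}\label{thm:reg}
Let $A\in\R^{n\times d}$ have rank $d$, let $c\in\R^n$, and let $\sigma,\xi,\delta\in(0,1)$. With probability $\ge1-\delta$, a point within $\ell_2$ distance $\xi$ of the minimizer of $\Phi(x)+\frac\sigma2\|x\|_2^2$ can be computed in time $n^\omega\subp(\frac{n}{\sigma\xi\delta})$.
\end{theorem}

\paragraph{Compression.} The recursion behind Theorem~\ref{thm:reg} works with a slightly larger class of functions. Split the coordinates of $\R^{nm}$ into $n$ blocks of size $m$. For $x\in\R^n$, let $X$ be the diagonal matrix equal to $x_i$ on block $i$. A \emph{block objective of width $m$} is a function
\[
f(x)=\log\det(V^\top e^{X}V),
\]
where the columns of $V$ form a basis of a subspace $\cV\subseteq\R^{nm}$. We write
\[
D_f(x,y):=f(x)-f(y)-\ip{\nabla f(y)}{x-y}
\]
for the Bregman divergence. Our main technical result says that $Nf$, which has width $Nm$, can be imitated by an objective whose width is no larger than that of $f$.

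\begin{theorem}\label{thm:compress}
There are absolute constants $K,C_0\in\mathbb N$ for which the following holds. Let $N\ge C_0\log(2n)$ be an integer and $M:=2N^{20K}$. Given a block objective $f$ of width $m\in\{M,2M,\dots,NM\}$ and a point $y\in\R^n$, one can sample a block objective $g$ of width $M$, in time $n^\omega N^{O(1)}$, with this property. For each fixed $x\in\R^n$ with $\|\nabla f(x)-\nabla f(y)\|_\infty\le N^{-K}m$, with probability $\ge1-e^{-N/2}$, the vector
\[
\zeta:=\big(\nabla g(x)-\nabla g(y)\big)-N\big(\nabla f(x)-\nabla f(y)\big)
\]
satisfies, for all $w\in\R^n$,
\begin{equation}\label{eq:compress}
|\ip{\zeta}{w-x}|\le\frac{D_f(w,x)+D_f(x,y)+D_f(w,y)}{N^2}+\frac{N^K}{m}\|\nabla f(x)-\nabla f(y)\|_2^2 .
\end{equation}
\end{theorem}

The sampler does not know $x$, and there is no restriction on the distance from $x$ to $y$. We will take $x$ to be the minimizer we are looking for.

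\paragraph{Computational model and limitations.} As in \cite{JLT25}, we count operations in the real RAM model. We allow exponentials, square roots, and Gaussian samples, and we make no claim about finite precision. The dependence on $1/\epsilon$ and $\Delta$ is subpolynomial, not polylogarithmic. Finally, $n^\omega$ matches the evaluation cost $nd^{\omega-1}$ only when $n=d^{1+o(1)}$. For tall, well-conditioned inputs the algorithm of \cite{JLT25} remains faster, and we do not obtain $nd^{\omega-1}n^{o(1)}$ for all shapes.

\subsection{Our techniques}

\paragraph{Reducing the condition number.} A block objective of width $m$ has Hessian at most $mI$. So $F=f+\frac\sigma2\|\cdot\|_2^2-\ip c\cdot$ has condition number about $m/\sigma$. Multiplying $F$ by $N$ changes neither the minimizer nor this ratio. But if we then replace $Nf$ by its compression $g$, the width drops back while the regularizer keeps its factor of $N$. The new problem is better conditioned by a factor of about $N$, and we solve it recursively. Each level makes polylogarithmically many recursive calls and there are about $\log_N(1/\sigma)$ levels. Balancing this overhead against $N^{O(1)}$ gives Theorem~\ref{thm:reg}.

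\paragraph{Two points suffice.} The minimizer of the compressed problem depends on the randomness in $g$. It may also be far away, where entries that are now exponentially small have become large. This seems to call for an approximation of $Nf$ that is uniform over $\R^n$.

We avoid this by adding one uncompressed copy of $f$ to the new problem. Monotonicity of $\nabla g$ then lets us bound the error of the new minimizer using the gradient of $g$ at just two points, the current iterate and the true minimizer. Both are fixed before $g$ is drawn. The uncompressed copy carries only a $1/N$ share of the weight, so the compression error must be much smaller than $1/N$. This is why the width $M$ is a large power of $N$. The cost is small, because widths grow only additively from one level to the next.

\paragraph{Analyzing the compression.} We shrink the width in many small rounds. A round rotates each block at random, contracts an $\frac\eta2$ fraction of its coordinates, and deletes another $\frac\eta2$ fraction. Its effect on the gradient is a flow in the graph whose Laplacian is the Hessian. To first order, the contractions and deletions cancel. We bound the remainder through commutators with the orthogonal projection that represents the objective. These commutators grow by only a factor $1+O(\eta)$ per round, hence by $N^{O(1)}$ in total, which we can afford. Cutting $w-x$ into layers of unit height turns the resulting quadratic estimates into the global bound \eqref{eq:compress}.

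\subsection{Related work}

\paragraph{Scaling algorithms.} The closest work is \cite{JLT25}, which builds on the box-constrained Newton's method of \cite{CMTV17,ALOW17}. We use their observation that the Hessian of $\Phi$ is a graph Laplacian, and their Hessian stability bound. We do not use Newton steps or sparsification. First-order methods for $\Phi$ were studied in \cite{AKS20}, and membership in matroid polytopes goes back to Cunningham \cite{Cun84}.

\paragraph{Multilevel methods.} Our recursion is a nonlinear relative of the squaring chain of Peng and Spielman \cite{PS14}, with random minors in place of sparsifiers. Controlling many small random eliminations is in the spirit of \cite{KS16}. Adding a linear term to a surrogate so that it has a prescribed gradient at the current point is standard in nonlinear multigrid \cite{Bra77} and distributed optimization \cite{SSZ14}.

\paragraph{Random linear algebra for matroids.} Randomly mixed copies of a matrix represent matroid unions \cite{NSV94}, and appear as blow-ups in noncommutative rank computation \cite{IQS17}. Small random representations preserve cuts between terminals \cite{KW20}. Those results concern ranks, whereas we need quantitative control of gradients. The minors we take correspond to conditioning a determinantal measure \cite{Lyo03}.

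\section{Preliminaries}

Section~\ref{ssec:notation} fixes notation, and Section~\ref{ssec:block} collects the properties of block objectives that we need.

\subsection{Notation}\label{ssec:notation}

For an $nm\times nm$ matrix $B$, we write $B_{ij}$ for its $m\times m$ blocks. As above, $X,Y,Z$ are the diagonal matrices associated with $x,y,z\in\R^n$. We write $[B,B']:=BB'-B'B$, so that
\begin{equation}\label{eq:comm}
\nF{[Z,B]}^2=\sum_{i,j}\nF{B_{ij}}^2(z_i-z_j)^2 .
\end{equation}
Products, inverses, kernels, and rank profiles of $s\times s$ matrices take $O(s^\omega)$ time \cite{IMH82}.

The \emph{layers} of $z\in\R^n$ are the vectors $z^{(\ell)}_i:=\min(1,\max(0,z_i-\ell))$ for $\ell\in\mathbb Z$. All but finitely many are constant vectors, and the others sum to $z$ plus a constant vector. Let $h(s):=\min(s^2,|s|)$, and note that $h(s+s')\le4h(s)+4h(s')$. The numbers $|z^{(\ell)}_i-z^{(\ell)}_j|$ lie in $[0,1]$ and sum to $|z_i-z_j|$, and at most $|z_i-z_j|+2$ of them are nonzero. Hence
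\begin{equation}\label{eq:layers}
\tfrac13h(z_i-z_j)\le\sum_\ell\big(z^{(\ell)}_i-z^{(\ell)}_j\big)^2\le h(z_i-z_j).
\end{equation}

\subsection{Block objectives}\label{ssec:block}

Up to an additive constant, a block objective depends only on its subspace $\cV$. Taking the direct sum of subspaces adds the objectives and their widths. Let $P(x)$ be the orthogonal projection onto $e^{X/2}\cV$. It can be computed in $O((nm)^\omega)$ time.

\begin{fact}[Sections 2.2 and 3.1 of \cite{JLT25}]\label{fact:derivs}
For a block objective $f$ of width $m$,
\[
\nabla_if(x)=\Tr P_{ii}(x)\in[0,m],\qquad z^\top\nabla^2f(x)z=\sum_{i<j}\nF{P_{ij}(x)}^2(z_i-z_j)^2\le m\|z\|_2^2 .
\]
Moreover, $\nabla^2f(x)\succeq e^{-2\|x-y\|_\infty}\nabla^2f(y)$ for all $x,y$.
\end{fact}

The reference treats $m=1$, and the general case follows by restricting to vectors that are constant on blocks. By averaging the Hessian along a segment, for any $x,y$ there is a graph Laplacian $L$ with
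\begin{equation}\label{eq:avg}
\nabla f(x)-\nabla f(y)=L(x-y).
\end{equation}
The next lemma gives two lower bounds on the divergence that hold at any distance.

\begin{lemma}\label{lem:div}
Let $f$ be a block objective, $x,y\in\R^n$, and $z:=x-y$. Then
\[
\nF{P(x)-P(y)}^2\le2D_f(x,y),\qquad\sum_{i<j}\nF{P_{ij}(y)}^2\,h(z_i-z_j)\le9D_f(x,y).
\]
\end{lemma}
\begin{proof}
Let $U$ be an orthonormal basis of $e^{Y/2}\cV$, so that $f(y+\lambda z)-f(y)=\log\det(U^\top e^{\lambda Z}U)$. Then $U':=e^{Z/2}U(U^\top e^ZU)^{-1/2}$ is an orthonormal basis of $e^{X/2}\cV$. If $s_1,s_2,\dots\in(0,1]$ are the singular values of $U^\top U'$, then
\[
\tfrac12\nF{P(x)-P(y)}^2=\sum_j(1-s_j^2)\le-\log\big(\det(U^\top U')^2\big)=D_f(x,y)-2D_f(\tfrac{x+y}2,y).
\]
This proves the first bound.

For the second, write $d(z):=D_f(y+z,y)$. Both $d$ and $\nabla^2f$ are unchanged by adding a constant vector to the argument. If $v,v'$ are sums of layers of $z$, then $(v_i-v_j)(v'_i-v'_j)\ge0$ for all $i,j$, so
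\[
d(v+v')-d(v)-d(v')=\int_0^1\!\!\int_0^1v^\top\nabla^2f(y+\lambda v+\lambda'v')\,v'\,\mathrm d\lambda\,\mathrm d\lambda'\ge0 .
\]
Therefore $d(z)\ge\sum_\ell d(z^{(\ell)})$. A layer $v$ is within $\frac12$ of a constant vector in $\ell_\infty$, so Fact~\ref{fact:derivs} gives
\[
d(v)\ge\int_0^1(1-\lambda)e^{-\lambda}\,\mathrm d\lambda\cdot v^\top\nabla^2f(y)v=\tfrac1e\,v^\top\nabla^2f(y)v .
\]
Sum over the layers, and use \eqref{eq:layers} and $3e<9$.
\end{proof}

\section{Optimizing Barthe's Objective via Recursive Compression}\label{sec:opt}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:reg}, assuming Theorem~\ref{thm:compress}. Section~\ref{ssec:coarse} locates the minimizer coarsely in $\ell_\infty$, Section~\ref{ssec:step} gives the recursion, and Sections~\ref{ssec:regproof} and~\ref{ssec:mainproof} complete the proofs.

Fix $K,N,M$ as in Theorem~\ref{thm:compress}, with $N\ge1000$. An \emph{instance} is a function
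\[
F(x)=f(x)-\ip cx+\frac\sigma2\|x\|_2^2,
\]
where $f$ is a block objective of width $m$, $c\in\R^n$, and $\sigma>0$. Let $\xs$ be its minimizer and $\chi:=m/\sigma$. Since $c-\sigma\xs=\nabla f(\xs)$, we have $\|c/\sigma-\xs\|_\infty\le\chi$.

\subsection{Coarse localization}\label{ssec:coarse}

Gradient descent improves this $\ell_\infty$ bound by any fixed factor, in a number of steps that does not depend on $\chi$.

\begin{lemma}\label{lem:coarse}
For $\beta\in(0,\frac12)$, a point $t$ with $\|t-\xs\|_\infty\le\beta\chi$ can be computed deterministically from $O(\beta^{-2}\log(2n)\log\frac1\beta)$ gradients of $f$.
\end{lemma}
\begin{proof}
Let $p:=\lceil\log_2n\rceil+2$ and $\gamma:=\beta^2/(8p)$, so that $\|v\|_\infty\le\|v\|_p\le2\|v\|_\infty$ for all $v$. Start from $x_0:=c/\sigma$ and iterate $x_{j+1}:=x_j-\frac\gamma\sigma\nabla F(x_j)$. By \eqref{eq:avg}, the errors $z_j:=x_j-\xs$ satisfy
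\[
z_{j+1}=(1-\gamma)z_j-\tfrac\gamma\sigma L_jz_j,
\]
where $L_j$ is a graph Laplacian and $\|L_jz_j\|_\infty=\|\nabla f(x_j)-\nabla f(\xs)\|_\infty\le m$.

We use the standard inequality $\|v+v'\|_p^2\le\|v\|_p^2+\ip{\nabla\|v\|_p^2}{v'}+(p-1)\|v'\|_p^2$ with $v=(1-\gamma)z_j$. The coordinates of $\nabla\|v\|_p^2$ are ordered in the same way as those of $z_j$, so this vector has nonnegative inner product with $L_jz_j$. Hence
\[
\|z_{j+1}\|_p^2\le(1-\gamma)\|z_j\|_p^2+4p\gamma^2\chi^2,\qquad\text{and so}\qquad\|z_j\|_p^2\le4\chi^2\big((1-\gamma)^j+p\gamma\big).
\]
This is at most $\beta^2\chi^2$ once $j\ge\gamma^{-1}\log(8/\beta^2)$.
\end{proof}

\subsection{The recursion}\label{ssec:step}

The following procedure aims to return a point within $\ell_2$ distance $\xi\le1$ of $\xs$.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
$\mathsf{Solve}(F,\xi)$
\begin{enumerate}
\item If $\chi\le N^{K+3}$, run gradient descent from $c/\sigma$ to accuracy $\xi$ and return the result.
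\item Set $\beta:=N^{-K-2}$, $\lambda:=\frac1{100N}$, and $\xi':=\frac\xi{2\chi}$. Compute $t$ by Lemma~\ref{lem:coarse}, and fix the box $\mathcal B:=\{x:\|x-t\|_\infty\le\beta\chi\}$.
\item Repeat $\lceil\log_2(n\chi/\xi)\rceil$ times:
\begin{enumerate}
\item $y\gets\mathsf{Solve}\big(F+\frac{N\sigma}2\|\cdot-t\|_2^2,\ \xi'\big)$.
\item Sample $g$ by applying Theorem~\ref{thm:compress} to $(f,y)$.
\item Let $\widetilde F(x):=f(x)+g(x)-\ip{\tilde c}x+\frac{(N+1)\sigma}2\|x\|_2^2$, with $\tilde c$ chosen so that $\nabla\widetilde F(y)=(N+1-\lambda)\nabla F(y)$.
\item $t\gets$ the Euclidean projection of $\mathsf{Solve}(\widetilde F,\xi')$ onto $\mathcal B$.
\end{enumerate}
\item Return $t$.
\end{enumerate}
\end{minipage}}
\end{center}

Both recursive calls are on instances, up to an additive constant. They have regularization $(N+1)\sigma$, and widths $m$ and $m+M$ respectively. Step 3(a) makes the gradient small enough for Theorem~\ref{thm:compress} to apply, and Step 3(d) makes the progress.

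\begin{lemma}\label{lem:step}
Consider one pass of Step 3 that starts from $t\in\mathcal B$, and suppose the call in 3(a) achieves its accuracy. Then $\|\nabla f(\xs)-\nabla f(y)\|_\infty\le N^{-K}m$. If in addition \eqref{eq:compress} holds with $x=\xs$, and the call in 3(d) achieves its accuracy, then the new point $t^+$ satisfies
\[
\|t^+-\xs\|_2\le\tfrac14\|t-\xs\|_2+\tfrac\xi4 .
\]
\end{lemma}
\begin{proof}
\emph{The proximal step.} The function in 3(a) has an $(m+(N+1)\sigma)$-Lipschitz gradient. So there is $t'$ with
\[
\nabla F(y)=N\sigma(t'-y),\qquad\|t'-t\|_2\le\frac{\chi+N+1}N\,\xi'\le\frac\xi2 .
\]
Since $t,\xs\in\mathcal B$ and $\beta\chi\ge1$, we have $\|t'-\xs\|_\infty\le3\beta\chi$. Put $r:=\|t'-\xs\|_2$.

By \eqref{eq:avg}, $\nabla f(y)-\nabla f(\xs)=L(y-\xs)$ for a graph Laplacian $L$. As $\nabla F(\xs)=0$, it follows that
\[
\big(L+(N+1)\sigma I\big)(y-\xs)=N\sigma(t'-\xs).
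\]
Thus $\|y-\xs\|_p\le\|t'-\xs\|_p$ for $p=2$ and $p=\infty$, because $L$ is positive semidefinite and diagonally dominant. The same equation then gives $\|\nabla f(y)-\nabla f(\xs)\|_p\le3N\sigma\|t'-\xs\|_p$. For $p=\infty$ this is at most $9N\beta m\le N^{-K}m$, which is the first claim. For $p=2$, using $\chi>N^{K+3}$,
\begin{equation}\label{eq:small}
\frac{N^K}m\|\nabla f(y)-\nabla f(\xs)\|_2^2\le\frac{9N^{K+2}\sigma r^2}\chi\le\frac{9\sigma r^2}N .
\end{equation}
Also, since $\ip v{v'}\le\frac14\|v+v'\|_2^2$,
\begin{equation}\label{eq:D2}
D_F(\xs,y)\le\ip{\nabla F(y)}{y-\xs}=N\sigma\ip{t'-y}{y-\xs}\le\frac{N\sigma r^2}4 .
\end{equation}

\emph{The compressed step.} Let $w$ be the exact minimizer of $\widetilde F$, and set
\[
D_1:=D_F(w,\xs),\qquad D_2:=D_F(\xs,y),\qquad D_3:=D_F(w,y).
\]
With $\zeta$ as in Theorem~\ref{thm:compress}, we have $\nabla\widetilde F(\xs)-\nabla\widetilde F(y)=-(N+1)\nabla F(y)+\zeta$. By the choice of $\tilde c$, this gives
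\[
\nabla\widetilde F(\xs)=-\lambda\nabla F(y)+\zeta .
\]
The function $\widetilde F-F$ is convex, so its gradient is monotone. Therefore
\begin{align*}
D_1&\le\ip{\nabla F(w)-\nabla F(\xs)}{w-\xs}\le\ip{\nabla\widetilde F(w)-\nabla\widetilde F(\xs)}{w-\xs}\\
&=\lambda\ip{\nabla F(y)}{w-\xs}-\ip\zeta{w-\xs}=\lambda(D_1+D_2-D_3)-\ip\zeta{w-\xs}.
\end{align*}
The last step is the three-point identity, which follows by expanding the three divergences and using $\nabla F(\xs)=0$. Since $D_f\le D_F$ and $N^{-2}\le\lambda$, the bounds \eqref{eq:compress} and \eqref{eq:small} give
\[
|\ip\zeta{w-\xs}|\le\lambda(D_1+D_2+D_3)+\frac{9\sigma r^2}N .
\]
The $D_3$ terms cancel. Using \eqref{eq:D2},
\[
(1-2\lambda)D_1\le\frac{\sigma r^2}{200}+\frac{9\sigma r^2}N,\qquad\text{so}\qquad\frac\sigma2\|w-\xs\|_2^2\le D_1\le\frac{\sigma r^2}{32}.
\]
Hence $\|w-\xs\|_2\le r/4$. Projecting onto $\mathcal B$ does not increase the distance to $\xs$, so $\|t^+-\xs\|_2\le\frac r4+\xi'$. Finally, $r\le\|t-\xs\|_2+\frac\xi2$ and $\xi'\le\frac\xi8$.
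\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}\label{ssec:regproof}

\begin{proof}
Let $\Lambda:=\max(16,\frac n{\sigma\xi\delta})$ and $N:=\lceil\exp(C\sqrt{\log\Lambda\log\log\Lambda})\rceil$ for a large constant $C$. Note that $N\ge\log^C\Lambda$. We call $\mathsf{Solve}$ on $M$ times the given function. This is an instance of width $M$, formed from $M$ copies of the column span of $A$, and it has $\chi=1/\sigma\le\Lambda$.

Each recursive call multiplies $\chi$ by at most $2/N$. So the depth is at most $1+\log\Lambda/\log(N/2)<N$. Every width is therefore a multiple of $M$ that is at most $NM$, as Theorem~\ref{thm:compress} requires. Each level divides the accuracy by at most $2\Lambda$, so every call has $\log(1/\xi)=O(\log^2\Lambda)$ and makes $O(\log^2\Lambda)$ recursive calls. The total number of calls is
\[
\big(O(\log^2\Lambda)\big)^{2+\log\Lambda/\log(N/2)}\le N
\]
when $C$ is large. Outside its recursive calls, each call performs $N^{O(1)}$ gradient evaluations and compressions. This includes Step 1, where the condition number is at most $N^{K+3}+1$. The total time is $n^\omega N^{O(1)}=n^\omega\subp(\Lambda)$.

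Each compression uses fresh randomness, drawn after $y$ and $\xs$ are determined. So the probability that some compression satisfies the hypothesis of Theorem~\ref{thm:compress} at $x=\xs$ but violates \eqref{eq:compress} is at most $Ne^{-N/2}\le\delta$. Suppose this does not happen. We show that every call achieves its accuracy, by induction from the deepest calls. The error after Step 2 is at most $\sqrt n\chi$. By Lemma~\ref{lem:step}, the error after $j$ passes is at most $4^{-j}\sqrt n\chi+\xi/3$, which is at most $\xi$ at the end of the loop.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:mainproof}

\begin{proof}
Let $\gamma:=\epsilon c_{\min}/2$, $\sigma:=\gamma^2/(16\Delta)$, and $F:=\Phi+\frac\sigma2\|\cdot\|_2^2$. Apply Theorem~\ref{thm:reg} with $\xi=\gamma/4$, which takes the stated time. Since $\nabla F$ is $2$-Lipschitz, the output $x$ has $\|\nabla F(x)\|_2\le\gamma/2$ and $F(x)\le F(0)+1$.

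\emph{Case 1: $\sigma\|x\|_2\le\gamma/2$.} Then $\|\nabla\Phi(x)\|_2\le\gamma$. Use a Cholesky factorization to compute $\mathsf R$ with $\mathsf R^\top\mathsf R=(A^\top e^XA)^{-1}$. Then $\nabla_i\Phi(x)=e^{x_i}\|\mathsf Ra_i\|_2^2-c_i$, so $c_i/\|\mathsf Ra_i\|_2^2$ is within a factor $e^{\pm\epsilon}$ of $e^{x_i}$. Since $\sum_ie^{x_i}(\mathsf Ra_i)(\mathsf Ra_i)^\top=I$, the matrix $\mathsf R$ is a $(c,\epsilon)$-Forster transform.

\emph{Case 2: $\sigma\|x\|_2>\gamma/2$.} Then $\frac\sigma2\|x\|_2^2>2\Delta\ge\Delta+1$, so
\begin{equation}\label{eq:drop}
\Phi(x)<\Phi(0)-\Delta .
\end{equation}
If $\Phi$ has a minimizer of $\ell_\infty$ norm at most $\log\kappa$, then convexity gives
\[
\Phi(0)-\min\Phi\le\|\nabla\Phi(0)\|_1\log\kappa\le2d\log\kappa.
\]
So this case cannot occur with $\Delta=1+2d\log\kappa$.

Otherwise $\Delta\ge\Delta(A)$. Order the rows so that $x_1\ge\dots\ge x_n$. Let $B$ be the basis chosen greedily in this order, and let $r_j$ be the rank of the first $j$ rows. By the Cauchy--Binet formula,
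\[
\Phi(x)\ge\ip{\mathbf1_B-c}x+\log\det(A_B)^2\ge\ip{\mathbf1_B-c}x+\Phi(0)-\Delta .
\]
Together with \eqref{eq:drop} and summation by parts, this shows
\[
0>\ip{\mathbf1_B-c}x=\sum_{j<n}(x_j-x_{j+1})\Big(r_j-\sum_{i\le j}c_i\Big).
\]
So for some $j$ the first $j$ rows span a heavy subspace. We find it by computing the rank profile.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{thm:main} with $\Delta=d(2b+\log n)$ and $\epsilon=\frac1{4dq}$, noting that $c_{\min}\ge1/q$. If it returns a heavy subspace we are done. Suppose it returns a transform $\mathsf R$, and let $\cU$ be any subspace. Taking the trace of the inequality in Definition 1 over $\mathsf R\,\cU$ gives
\[
\sum_{i:a_i\in\cU}c_i\le e^\epsilon\dim\cU<\dim\cU+\tfrac1q .
\]
The left side is a multiple of $1/q$, so $\cU$ is not heavy.
\end{proof}

\section{Compressing Block Objectives}\label{sec:compress}

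In this section we prove Theorem~\ref{thm:compress}. It is convenient to represent a subspace with projection $P$ by its \emph{reflection} $S:=2P-I$, which is symmetric and orthogonal. Section~\ref{ssec:minor} describes how $S$ changes when we take a minor. Section~\ref{ssec:rot} gives the probabilistic estimates, Section~\ref{ssec:round} analyzes one round, and Section~\ref{ssec:compressproof} combines the rounds.

Set $k:=N^{17K}$. Throughout, $K\ge2$ and $N\ge C_0\log(2n)$, where $C_0$ is sufficiently large in terms of $K$. The letter $C$ denotes absolute constants that do \emph{not} depend on $K$.

\paragraph{One round.} Let $\cV\subseteq\R^{nm}$ be the current subspace. In each block, assign the first $k$ coordinates to $R_+$, the next $k$ to $R_-$, and the rest to $T$. Let $R:=R_+\cup R_-$. Draw $O=O_1\oplus\dots\oplus O_n$ with independent Haar-distributed $O_i\in\mathrm{SO}(m)$, and replace $\cV$ by
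\begin{equation}\label{eq:minor}
\{v_T:\ v\in O\cV,\ v_{R_+}=0\}.
\end{equation}
In matroid language, we contract $R_+$ and delete $R_-$. The width becomes $m-2k$. Since $X$ is scalar on each block, this operation commutes with scaling by $e^{X/2}$. So one round acts in the same way on the subspaces associated with all points $x$.

Let $J$ be the diagonal matrix equal to $+1$ on $R_+$, $-1$ on $R_-$, and $0$ on $T$. Let $\Pi:=J^2$ and $\eta:=2k/m$. The current width $m$ will always lie in $[M,2N^2M]$, which implies
\begin{equation}\label{eq:eta}
\eta\le N^{-3K},\qquad m\eta^4\ge N^2/4 .
\end{equation}

\subsection{Minors of reflections}\label{ssec:minor}

\begin{lemma}\label{lem:minor}
Let $S$ be the reflection of a subspace $\cU$, and suppose $\nop{\Pi S\Pi}\le\theta\le\frac12$. Let $G$ be the inverse of $(S+J)_{RR}$, padded with zeros. Then $\nop G\le2$ and $\nop{G-J}\le2\theta$. The reflection of $\{v_T:v\in\cU,\ v_{R_+}=0\}$ is $\widetilde S:=(S-SGS)_{TT}$, and it has the following properties.
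\begin{enumerate}
\item For all $z\in\R^n$,
\[
\Tr(Z_{TT}\widetilde S)-\Tr(ZS)=\sum_{i,j}\ip{(GS)_{ij}}{S_{ij}}\,(z_i-z_j).
\]
\item For every symmetric $Q$ that commutes with $J$,
\[
\nF{[Q_{TT},\widetilde S]}^2\le\nF{[Q,S]}^2+80\nF{\Pi[Q,S]}^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The bounds on $G$ hold because $J_{RR}$ is orthogonal and $G-J=-G\,\Pi S\Pi\,J$.

Let $E$ consist of the columns of $I-GS$ indexed by $T$. The rows of $E$ in $T$ form the identity. The matrix $(S+J)E$ vanishes on the rows in $R$ and equals $\widetilde S$ on the rows in $T$. Define
\[
\cU_+:=\{v\in\cU:v_{R_+}=0\},\qquad\cU_-:=\{v\in\cU^\perp:v_{R_-}=0\}.
\]
For $v\in\cU_\pm$ we have $(S+J)v=\pm(v-\Pi v)$. The rows in $R$ of this equation force $v=Ev_T$, and the rows in $T$ then give $\widetilde Sv_T=\pm v_T$. So $v\mapsto v_T$ embeds $\cU_\pm$ in the $\pm1$ eigenspace of the symmetric matrix $\widetilde S$. Since $\dim\cU_++\dim\cU_-\ge nm-|R|=|T|$, these images are the full eigenspaces and they span $\R^T$. Thus $\widetilde S$ is the claimed reflection.

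For the first property, we use $\Pi SGS\Pi=\Pi S\Pi-J+JGJ$, along with $\Tr(ZJ)=0$ and $\Tr(ZJGJ)=\Tr(ZG)$. These give
\begin{align*}
\Tr(Z_{TT}\widetilde S)-\Tr(ZS)&=-\Tr(Z\Pi S)-\Tr(GSZS)+\Tr(Z\,\Pi SGS\Pi)\\
&=\Tr(GZ)-\Tr(GSZS)=\Tr(GS[S,Z]).
\end{align*}
Expanding the last trace by blocks yields the claim.

For the second property, let $B:=[Q,S]=[Q,S+J]$. Since $Q$ commutes with $\Pi$, the description of $(S+J)E$ above gives $E^\top BE=[Q_{TT},\widetilde S]$. Next, from $G=\Pi G\Pi$ and $\nop G\le2$,
\[
EE^\top\preceq(I-GS)(I-SG)=I-GS-SG+G^2\preceq I+6\Pi+2S\Pi S .
\]
In particular $\nop E^2\le9$. The matrix $B$ is antisymmetric and satisfies $SB=-BS$. So $\Pi B$, $\Pi SB$, $B\Pi$, and $BS\Pi$ all have the same Frobenius norm, say $\nu$. Applying the bound on $EE^\top$ on each side in turn,
\[
\nF{E^\top BE}^2\le\nF{E^\top B}^2+8\cdot9\nu^2\le\nF B^2+80\nu^2 .\qedhere
\]
\end{proof}

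\subsection{Random rotations}\label{ssec:rot}

We use two results from random matrix theory.

\begin{fact}[Theorem 5.17 of \cite{Mec19}]\label{fact:conc}
Let $\psi$ be a function of $O=O_1\oplus\dots\oplus O_n$ that is $L$-Lipschitz in the Frobenius norm, where the $O_i\in\mathrm{SO}(m)$ are independent and Haar-distributed. Then $\Pr[\psi\ge\mathbb E\psi+s]\le\exp(-(m-2)s^2/(24L^2))$ for all $s>0$.
\end{fact}

\begin{fact}[Theorem 3.1 of \cite{CD12}, see also \cite{Tro08}]\label{fact:sub}
Let $B$ be a symmetric $p\times p$ matrix with zero diagonal and $\nop B<1$. Let $r\in(0,1)$ and $N\ge\log p$. Suppose all entries of $B$ have magnitude at most $\frac r{4N}$. If $\mathcal I$ is a uniformly random subset of $[p]$ of a fixed size at most $\frac{r^2p}{120N}$, then $\Pr[\nop{B_{\mathcal I\mathcal I}}\ge r]\le216e^{-N}$.
\end{fact}

Fact~\ref{fact:sub} is the cited theorem applied to the matrix $(I+B)^{1/2}$, which has unit-norm columns, with their parameter $\alpha$ set to $N/\log p$.

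For a matrix $B$, let $B^\circ$ be obtained by subtracting $\frac{\Tr B_{ii}}mI$ from each diagonal block $B_{ii}$.

\begin{lemma}\label{lem:rot}
Fix two reflections on $\R^{nm}$, and let $S,S'$ be their conjugates by $O$. With probability $1-O(n^2m^2e^{-N})$, the following hold for all $i,j\in[n]$.
\begin{enumerate}
\item $|\Tr(J_{ii}B)|\le\eta^2\nF B$ when $B$ is $S_{ij}S_{ij}^\top$, or $S'_{ij}S_{ij}'^\top$, or their difference.
\item $\nF{(\Pi B)_{ij}}^2\le2\eta\nF{B_{ij}}^2$ and $\nF{(\Pi B^\circ\Pi)_{ij}}\le2\eta\nF{B_{ij}}$ for $B\in\{S,S',S'-S\}$.
\item $\nop{\Pi B^\circ\Pi}\le N^{-K}$ for $B\in\{S,S'\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Fact~\ref{fact:conc} and \eqref{eq:eta}, a $4L$-Lipschitz function of $O$ is within $\eta^2L$ of its mean except with probability $e^{-N}$. We apply this $O(n^2m^2)$ times.

Each $B$ in item 1 has the form $O_iB_0O_i^\top$ with $B_0$ fixed. So $\Tr(J_{ii}B)$ has mean $\Tr(J_{ii})\Tr(B_0)/m=0$ and is $2\nF B$-Lipschitz, which proves item 1.

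In the same way, $\nF{(\Pi B)_{ij}}^2=\Tr(\Pi_{ii}B_{ij}B_{ij}^\top)$ has mean $\eta\nF{B_{ij}}^2$ and is $2\nF{B_{ij}}^2$-Lipschitz. This gives the first half of item 2.

Each entry of $B^\circ_{ij}$ has mean zero and second moment at most $2\nF{B_{ij}}^2/m^2$. For $i\ne j$, and for off-diagonal entries when $i=j$, this holds by symmetry among the entries. For diagonal entries it follows from $\mathbb E(v^\top B_0v)^2=\frac{2\nF{B_0}^2}{m(m+2)}$, valid for a uniform unit vector $v$ and a traceless symmetric $B_0$. So $\nF{(\Pi B^\circ\Pi)_{ij}}$ has mean at most $\sqrt2\eta\nF{B_{ij}}$. It is $2\nF{B_{ij}}$-Lipschitz, which completes item 2.

For item 3, we have $\nop{B^\circ}\le2$, so each entry of $B^\circ$ is $4$-Lipschitz. We may thus assume that all entries have magnitude at most $\eta^2$. Remove the diagonal of $B^\circ$, divide by $5$, and apply Fact~\ref{fact:sub} with $r=N^{-K}/10$ to a set $\mathcal I$ of size $2\eta nm=4kn$ drawn independently of $O$. The hypotheses hold by \eqref{eq:eta}. We get
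\[
\nop{B^\circ_{\mathcal I\mathcal I}}\le5r+\eta^2\le N^{-K}.
\]
By a Chernoff bound, $\mathcal I$ has at least $2k$ elements in every block except with probability $ne^{-k/2}$. On that event, choose $2k$ of them uniformly in each block. The resulting principal submatrix has norm at most $\nop{B^\circ_{\mathcal I\mathcal I}}$. By invariance of Haar measure, its norm has the same law as $\nop{\Pi B^\circ\Pi}$.
\end{proof}

\subsection{Analysis of one round}\label{ssec:round}

We follow two reflections at once: $S$ for the point $y$, and $S'$ for the point $x$. Bold letters denote pairs $\bB=B\oplus B'$, and $\bZ:=Z\oplus Z$, $\bPi:=\Pi\oplus\Pi$. Let $\bW:=\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$ swap the two halves, so that $\nF{[\bW,\bB]}^2=2\nF{B'-B}^2$. For $z\in\R^n$, define
\[
|\bB|_z^2:=\nF{[\bW,\bB]}^2+\sum_{\ell\in\mathbb Z}\nF{[\bZ^{(\ell)},\bB]}^2 .
\]
The first term measures the difference between the two points. The second measures how strongly $\bB$ connects the different layers of $z$. We also write
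\[
\alpha_{ij}(\bB):=\nF{B'_{ij}-B_{ij}},\qquad\mu_{ij}(\bB):=\big(\nF{B_{ij}}^2+\nF{B'_{ij}}^2\big)^{1/2}.
\]

\begin{lemma}\label{lem:pair}
For all pairs $\bB_1,\bB_2$ and all $z\in\R^n$,
\[
\sum_{i,j}|z_i-z_j|\,\alpha_{ij}(\bB_1)\,\mu_{ij}(\bB_2)\le6\,|\bB_1|_z|\bB_2|_z .
\]
\end{lemma}
\begin{proof}
Let $h_{ij}:=h(z_i-z_j)$. By \eqref{eq:comm} and \eqref{eq:layers}, every pair satisfies $\sum\alpha_{ij}^2\le\frac12|\bB|_z^2$ and $\sum\mu_{ij}^2h_{ij}\le3|\bB|_z^2$. Since $\alpha_{ij}\le\sqrt2\mu_{ij}$, considering separately $|z_i-z_j|\le1$ and $|z_i-z_j|>1$ gives
\[
|z_i-z_j|\,\alpha_{ij}(\bB_1)\le\sqrt{h_{ij}}\,\Big(\alpha_{ij}(\bB_1)+\sqrt{2h_{ij}}\,\mu_{ij}(\bB_1)\Big).
\]
Multiply by $\mu_{ij}(\bB_2)$ and apply the Cauchy--Schwarz inequality.
\end{proof}

Besides $|\bS|_z$, we track three quantities:
\[
v_i:=\Tr S'_{ii}-\Tr S_{ii},\qquad u:=\frac{\|v\|_2}{\sqrt m},\qquad\theta:=N^{-K}+\max_i\frac{\max(|\Tr S_{ii}|,|\Tr S'_{ii}|)}m .
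\]
By Fact~\ref{fact:derivs}, $v$ is twice the difference of the gradients of the current objective at $x$ and $y$. This is the vector we want to preserve. None of these quantities is changed by the rotation $O$. Tildes denote values after the round.

\begin{lemma}\label{lem:round}
Suppose $\theta\le\frac12$ and the conclusions of Lemma~\ref{lem:rot} hold. Then for all $z\in\R^n$,
\begin{align}
|\widetilde\bS|_z&\le(1+C\eta)|\bS|_z,\label{eq:r1}\\
|\ip{\tilde v-v}z|&\le C\eta\,(\theta|\bS|_z+u)\,|\bS|_z,\label{eq:r2}\\
\tilde\theta&\le(1+C\eta)\theta,\label{eq:r3}\\
\tilde u&\le(1+C\eta)u+C\eta\theta|\bS|_z.\label{eq:r4}
\end{align}
\end{lemma}
\begin{proof}
By item 3 of Lemma~\ref{lem:rot}, $\nop{\bPi\bS\bPi}\le\theta$, so Lemma~\ref{lem:minor} applies to $S$ and $S'$. Its second property applies equally to $\bS$, with $J\oplus J$ in place of $J$. Let $\bG=G\oplus G'$ be the padded inverse, and $\bH:=\bG-J\oplus J$. Note that $\sqrt\eta\le\theta$.

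\emph{Commutator bounds.} Let $\bQ$ be $\bW$, or $\bZ$ for an arbitrary $z\in\R^n$. Put $u_{\bQ}:=u$ in the first case and $u_{\bQ}:=0$ in the second. Each such $\bQ$ is symmetric and commutes with $J\oplus J$. Summing item 2 of Lemma~\ref{lem:rot} over blocks gives
\begin{equation}\label{eq:c1}
\nF{[\bQ,\bPi\bS]}=\nF{\bPi[\bQ,\bS]}\le\sqrt{2\eta}\,\nF{[\bQ,\bS]},
\end{equation}
and also
\[
\nF{\bPi[\bQ,\bS]\bPi}\le2\eta\nF{[\bQ,\bS]}+\sqrt{2\eta}\,u_{\bQ}.
\]
The last term comes from the scalar parts $\frac{v_i}mI$ of the diagonal blocks of $S'-S$. The scalar parts of $S$ and $S'$ commute with $Z$, so they contribute nothing when $\bQ=\bZ$.

Next, $[\bQ,\bH]=-\bG[\bQ,\bS]\bG$ and $[\bQ,\bH\bS]=[\bQ,\bH]\bS+\bH\bPi[\bQ,\bS]$. Using $\nop\bG\le2$ and $\nop\bH\le2\theta$,
\begin{equation}\label{eq:c2}
\nF{[\bQ,\bH\bS]}\le C\sqrt\eta\,\big(\theta\nF{[\bQ,\bS]}+u_{\bQ}\big).
\end{equation}
Now square \eqref{eq:c1} and \eqref{eq:c2}, and sum over $\bQ=\bW$ and the layers of $z$. This gives
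\begin{equation}\label{eq:c3}
|\bPi\bS|_z\le\sqrt{2\eta}\,|\bS|_z,\qquad|\bH\bS|_z\le C\sqrt\eta\,(\theta|\bS|_z+u).
\end{equation}

\emph{Proof of \eqref{eq:r1}.} Combine the second property in Lemma~\ref{lem:minor} with \eqref{eq:c1}, and sum over the same $\bQ$.

\emph{Proof of \eqref{eq:r2}.} We have $G=J+H$ and $H=\Pi H$. So the first property in Lemma~\ref{lem:minor} reads
\begin{equation}\label{eq:flow}
\begin{gathered}
\Tr(Z_{TT}\widetilde S)-\Tr(ZS)=\sum_{i,j}\phi_{ij}(z_i-z_j),\\
\phi_{ij}:=\Tr(J_{ii}S_{ij}S_{ij}^\top)+\ip{(HS)_{ij}}{(\Pi S)_{ij}},
\end{gathered}
\end{equation}
and likewise for $S'$. Hence $\ip{\tilde v-v}z=\sum_{i,j}(\phi'_{ij}-\phi_{ij})(z_i-z_j)$. By item 1 of Lemma~\ref{lem:rot},
\[
|\phi'_{ij}-\phi_{ij}|\le\sqrt2\,\eta^2\alpha_{ij}(\bS)\mu_{ij}(\bS)+\alpha_{ij}(\bH\bS)\mu_{ij}(\bPi\bS)+\alpha_{ij}(\bPi\bS)\mu_{ij}(\bH\bS).
\]
Lemma~\ref{lem:pair} gives $|\ip{\tilde v-v}z|\le C\eta^2|\bS|_z^2+C|\bH\bS|_z|\bPi\bS|_z$. Now use \eqref{eq:c3} and $\eta\le\theta$.

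\emph{Proof of \eqref{eq:r3}.} Take $z$ to be the $i$th standard basis vector in \eqref{eq:flow}. Each block row of $S$ has squared Frobenius norm $m$, so $\nF{[\bZ,\bS]}^2\le4m$. All differences of coordinates of $z$ lie in $\{0,\pm1\}$. So item 1 of Lemma~\ref{lem:rot}, Cauchy--Schwarz, \eqref{eq:c1}, and \eqref{eq:c2} give
\[
|\Tr\widetilde S_{ii}-\Tr S_{ii}|\le\eta^2\nF{[\bZ,\bS]}^2+\nF{[\bZ,\bH\bS]}\nF{[\bZ,\bPi\bS]}\le C\eta\theta m .
\]
The same holds for $S'$. The new width is $(1-\eta)m$, and \eqref{eq:r3} follows.

\emph{Proof of \eqref{eq:r4}.} Let $s:=\nF{[\bW,\bS]}$, which is at most $|\bS|_z$ for every $z$. If $\tilde v=v$ the claim is immediate, so assume otherwise. Then $S\ne S'$ and $s>0$. Choose $z'$ parallel to $\tilde v-v$ with $8m\|z'\|_2^2=s^2$. By \eqref{eq:comm} and \eqref{eq:layers},
\[
|\bS|_{z'}^2\le s^2+8m\|z'\|_2^2=2s^2 .
\]
Applying \eqref{eq:r2} to $z'$ gives $\|\tilde v-v\|_2/\sqrt m\le C\eta(\theta s+u)$, which implies \eqref{eq:r4}.
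\end{proof}

\subsection{Proof of Theorem~\ref{thm:compress}}\label{ssec:compressproof}

\begin{proof}
In this proof $m$ is again the width of $f$, and $m_j$ is the width after $j$ rounds.

\emph{The algorithm.} Take the direct sum of $N$ copies of the subspace of $f$. Append $Nm$ dummy coordinates to each block, so that the width is $m_0:=2Nm$. In block $i$, add to the subspace the standard basis vectors of $\lfloor Nm-N\nabla_if(y)\rfloor$ of the dummy coordinates. The resulting objective is $Nf$ plus a linear function. Perform rounds \eqref{eq:minor} until the width is $M$, and let $g$ be the final objective. Since $2k$ divides $M$, we reach $M$ exactly, after at most $2N^{3K+2}$ rounds. Each round takes time $n^\omega N^{O(1)}$.

\emph{Initial values.} Let a subscript $j$ denote values after $j$ rounds. The padding makes $|\Tr S_{ii}|\le2$ at the point $y$. Also,
\[
v_0=2N(\nabla f(x)-\nabla f(y)),\qquad u_0^2=\frac{2N}m\|\nabla f(x)-\nabla f(y)\|_2^2 .
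\]
The hypothesis on $x$ therefore gives $\theta_0\le3N^{-K}$.

Fix $w$, and let $z:=w-x=(w-y)-(x-y)$. On the dummy coordinates, the two reflections are the same diagonal matrix. So \eqref{eq:comm}, \eqref{eq:layers}, and Lemma~\ref{lem:div} give
\begin{align}
|\bS_0|_z^2&\le8N\Big(\nF{P(x)-P(y)}^2+\sum_{i<j}\big(\nF{P_{ij}(x)}^2+\nF{P_{ij}(y)}^2\big)h(z_i-z_j)\Big)\notag\\
&\le304N\big(D_f(w,x)+D_f(x,y)+D_f(w,y)\big).\label{eq:init}
\end{align}
For the terms involving $P_{ij}(y)$, we used $h(s+s')\le4h(s)+4h(s')$.

\emph{Accumulated error.} The reflections entering a round are determined by the earlier rounds. So, by a union bound, the conclusions of Lemma~\ref{lem:rot} hold in every round with probability at least $1-e^{-N/2}$. This event does not depend on $w$, and we condition on it.

Let $C\in\mathbb N$ be the constant of Lemma~\ref{lem:round}, and let $\eta_j:=2k/m_j$. Then $\sum_j\eta_j\le\log(m_0/M)\le3\log N$. Hence both $\prod_j(1+C\eta_j)$ and $C\sum_j\eta_j$ are at most $\Gamma:=N^{3C}$. The constant $C$ does not depend on $K$, so we may now fix
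\[
K:=36C+6 .
\]
Then $\Gamma\theta_0\le\frac12$. By induction, Lemma~\ref{lem:round} applies in every round, and
\[
\theta_j\le\Gamma\theta_0,\qquad|\bS_j|_z\le\Gamma|\bS_0|_z,\qquad u_j\le\Gamma u_0+\Gamma^4\theta_0|\bS_0|_z .
\]
The final value of $v$ is $v_0+2\zeta$. Summing \eqref{eq:r2} over the rounds,
\[
|\ip\zeta z|\le\Gamma^6\big(\theta_0|\bS_0|_z+u_0\big)|\bS_0|_z\le\frac2{N^4}|\bS_0|_z^2+\frac{N^4\Gamma^{12}}4u_0^2 .
\]
The second step uses $\Gamma^6\theta_0\le N^{-4}$ and the AM--GM inequality. Substituting \eqref{eq:init} and the value of $u_0$, and noting that $\Gamma^{12}=N^{K-6}$, gives \eqref{eq:compress}.
\end{proof}

\begin{thebibliography}{CKLPPS22}
\small
\bibitem[AKS20]{AKS20} S. Artstein-Avidan, H. Kaplan, and M. Sharir. On radial isotropic position: theory and algorithms. arXiv preprint, 2020.
\bibitem[ALOW17]{ALOW17} Z. Allen-Zhu, Y. Li, R. Oliveira, and A. Wigderson. Much faster algorithms for matrix scaling. \emph{FOCS}, 2017.
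\bibitem[APS26]{APS26} J. Alman, S. Patel, and R. A. Servedio. Learning functions of halfspaces. arXiv:2603.08700, 2026.
\bibitem[Bar98]{Bar98} F. Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.} 134, 1998.
\bibitem[Bra77]{Bra77} A. Brandt. Multi-level adaptive solutions to boundary-value problems. \emph{Math. Comp.} 31, 1977.
\bibitem[CD12]{CD12} S. Chr\'etien and S. Darses. Invertibility of random submatrices via tail-decoupling and a matrix Chernoff inequality. \emph{Statist. Probab. Lett.} 82, 2012. arXiv:1103.3063.
\bibitem[CKLPPS22]{CKLPPS22} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, and S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{FOCS}, 2022.
\bibitem[CLL04]{CLL04} E. Carlen, E. Lieb, and M. Loss. A sharp analog of Young's inequality on $S^N$ and related entropy inequalities. \emph{J. Geom. Anal.} 14, 2004.
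\bibitem[CLS21]{CLS21} M. B. Cohen, Y. T. Lee, and Z. Song. Solving linear programs in the current matrix multiplication time. \emph{J. ACM} 68, 2021.
\bibitem[CMTV17]{CMTV17} M. B. Cohen, A. M\k{a}dry, D. Tsipras, and A. Vladu. Matrix scaling and balancing via box constrained Newton's method and interior point methods. \emph{FOCS}, 2017.
\bibitem[Cun84]{Cun84} W. H. Cunningham. Testing membership in matroid polyhedra. \emph{J. Combin. Theory Ser. B} 36, 1984.
\bibitem[DR24]{DR24} D. Dadush and A. Ramachandran. Strongly polynomial frame scaling to high precision. \emph{SODA}, 2024. arXiv:2402.04799.
\bibitem[DSW14]{DSW14} Z. Dvir, S. Saraf, and A. Wigderson. Breaking the quadratic barrier for 3-LCC's over the reals. \emph{STOC}, 2014.
\bibitem[DTK23]{DTK23} I. Diakonikolas, C. Tzamos, and D. M. Kane. A strongly polynomial algorithm for approximate Forster transforms and its application to halfspace learning. \emph{STOC}, 2023.
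\bibitem[For02]{For02} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.
\bibitem[HKLM20]{HKLM20} M. Hopkins, D. Kane, S. Lovett, and G. Mahajan. Point location and active learning: learning partitions almost optimally. \emph{FOCS}, 2020.
\bibitem[HM13]{HM13} M. Hardt and A. Moitra. Algorithms and hardness for robust subspace recovery. \emph{COLT}, 2013.
\bibitem[IMH82]{IMH82} O. H. Ibarra, S. Moran, and R. Hui. A generalization of the fast LUP matrix decomposition algorithm and applications. \emph{J. Algorithms} 3, 1982.
\bibitem[IQS17]{IQS17} G. Ivanyos, Y. Qiao, and K. V. Subrahmanyam. Non-commutative Edmonds' problem and matrix semi-invariants. \emph{Comput. Complexity} 26, 2017.
\bibitem[JLSW20]{JLSW20} H. Jiang, Y. T. Lee, Z. Song, and S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. \emph{STOC}, 2020.
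\bibitem[JLT25]{JLT25} A. Jambulapati, J. Li, and K. Tian. Radial isotropic position via an implicit Newton's method. arXiv preprint, April 2025.
\bibitem[KS16]{KS16} R. Kyng and S. Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. \emph{FOCS}, 2016.
\bibitem[KW20]{KW20} S. Kratsch and M. Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. \emph{J. ACM} 67, 2020.
\bibitem[Lyo03]{Lyo03} R. Lyons. Determinantal probability measures. \emph{Publ. Math. IH\'ES} 98, 2003.
\bibitem[Mec19]{Mec19} E. Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.
\bibitem[NSV94]{NSV94} H. Narayanan, H. Saran, and V. V. Vazirani. Randomized parallel algorithms for matroid union and intersection, with applications to arborescences and edge-disjoint spanning trees. \emph{SIAM J. Comput.} 23, 1994.
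\bibitem[PS14]{PS14} R. Peng and D. A. Spielman. An efficient parallel solver for SDD linear systems. \emph{STOC}, 2014.
\bibitem[SSZ14]{SSZ14} O. Shamir, N. Srebro, and T. Zhang. Communication-efficient distributed optimization using an approximate Newton-type method. \emph{ICML}, 2014.
\bibitem[Tro08]{Tro08} J. A. Tropp. Norms of random submatrices and sparse approximation. \emph{C. R. Math. Acad. Sci. Paris} 346, 2008.
\end{thebibliography}

\end{document}
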